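\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cory}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rnd}{\mathtt{rnd}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Borel Local Lemma and non-amenable groups]{The Borel Local Lemma fails for every non-amenable group}
\author{Claude}
\date{Autonomous unpublished manuscript}

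\begin{abstract}
We prove that the Borel version of the Lov\'asz local lemma fails for the Bernoulli action of every countable non-amenable group, even if the probability of failure is smaller than any power of the dependency degree. This was known only in the presence of free subgroups. Our main tool is a form of Marks's determinacy method which needs no free product structure: the players choose a subtree of an invariant random forest, and their strategies are matched up by mass transport. It also gives a characterization of amenability in terms of Borel colorings of forests. In the other direction, we prove the Borel local lemma for translation-invariant rules on every compact metrizable group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\textbf{Conventions.} We identify $n\in\N$ with the set $\{0,\ldots,n-1\}$. The letter $\Ga$ stands for a countable group, and all actions are Borel actions on standard Borel spaces. We write $\Om$ for the set of injective functions $\Ga\to[0,1]$ with the shift action. This action is free, and it is a conull part of the Bernoulli action on $[0,1]^\Ga$.

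\vspace{5pt}\textbf{Local Lemma.} Let $\Ga$ act on $X$, let $S\subset\Ga$ be finite and non-empty, and let $b\ge2$. The \emph{Schreier graph} $G(S)$ joins each $x\in X$ to the points of $Sx$. A \emph{local rule} $\mathbf R$ on $G(S)$ specifies for each $x$ a set $\mathbf R(x)\subset b^{Sx}$ of permitted assignments. A function $f\colon X\to b$ \emph{satisfies} $\mathbf R$ if $f|_{Sx}\in\mathbf R(x)$ for all $x$. Put
$$
p(x):=1-\frac{|\mathbf R(x)|}{b^{|Sx|}},\qquad \De:=\max_{x\in X}|\{y\in X\colon Sx\cap Sy\ne\emptyset\}|\le|S|^2 .
$$
By the local lemma of Erd\H os and Lov\'asz \cite{EL,AS}, a satisfying function exists as soon as
\begin{equation}\label{lll}
p(x)<\frac1{e\De}\qquad\text{for all }x\in X.
\end{equation}

\vspace{5pt}\textbf{Borel Local Lemma.} The following notion is due to Cs\'oka, Grabowski, M\'ath\'e, Pikhurko and Tyros \cite{CGMPT}.

\begin{definition}
\emph{The Borel local lemma holds} for an action if every Borel local rule on any of its Schreier graphs which fulfils \eqref{lll} is satisfied by a Borel function.
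\end{definition}

They proved that it holds for all actions of groups of subexponential growth, and asked how far this class of groups can be enlarged. Our main result is that it cannot be enlarged by a single non-amenable group.

\begin{theorem}[Failure of the Borel Local Lemma]\label{main}
Let $\Ga$ be non-amenable and consider its action on $\Om$. There is a constant $C$ such that for all $b,k\ge2$ there are a set $S\subset\Ga$ with $|S|\le(bk)^C$ and a Borel local rule on $G(S)$ which has $p(x)\le b^{1-k}$ for all $x$, and which no Borel function satisfies.

In particular, the Borel local lemma fails for a free probability measure preserving action of $\Ga$.
\end{theorem}

The theorem applies, for example, to Ol'shanskii's non-amenable groups without free subgroups \cite{Ol} and to free Burnside groups of large odd exponent \cite{Ad}. For fixed $b$ its rules have $p(x)\le\exp(-\De^{c})$ for some $c>0$ and all large $k$. So the failure persists if \eqref{lll} is replaced by any polynomial condition.

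\vspace{5pt}\textbf{The determinacy method without free subgroups.} Theorem~\ref{main} comes from finding the following structure inside the action.

\begin{definition}
Let $d,k\ge2$. A \emph{$(d,k)$-system of range $S$} in an action on $X$ is a non-empty Borel set $Z\subset X$ with Borel equivalence relations $E_0,\ldots,E_{d-1}$ on $Z$ such that
\begin{enumerate}[(i),nosep]
\item the $E_i$-class of each $x\in Z$ has $k$ elements and is contained in $Sx$;
\item the incidence graph between the points of $Z$ and the classes is acyclic (classes of different relations count as different vertices).
\end{enumerate}
It is a \emph{Marks system} if for every Borel $f\colon Z\to d$ there are $i\in d$ and an $E_i$-class on which $f$ is identically equal to $i$.
\end{definition}

Marks \cite{Ma} used Borel determinacy to obtain such systems from the shift action of the free product of $d$ copies of $\Z/k\Z$. We show that non-amenability alone produces them. Recall that an action is \emph{measure-hyperfinite} if, for every Borel probability measure, its orbit equivalence relation is hyperfinite on a conull set.

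\begin{theorem}\label{systems}
Let $\Ga$ act on $Y$, and suppose that either
\begin{enumerate}[(a),nosep]
\item $Y$ is a point and $\Ga$ is non-amenable, or more generally
\item the diagonal action on $Y\times\Om$ is not measure-hyperfinite.
\end{enumerate}
Then there is a constant $C$ such that for all $d,k\ge2$ the action on $Y\times\Om$ contains a Marks $(d,k)$-system whose range has at most $(dk)^C$ elements.
\end{theorem}

Besides Theorem~\ref{main}, this gives a necessary condition at the level of actions and a characterization of amenable groups. An orientation of a graph is \emph{sinkless} if each vertex has an outgoing edge.

\begin{cory}\label{actions}
If the Borel local lemma holds for an action of the form $Y\times\Om$, then this action is measure-hyperfinite.
\end{cory}

\begin{cory}\label{char}
Let $\mathcal F$ be the family of acyclic Borel subgraphs of the Schreier graphs of the action of $\Ga$ on $\Om$. The following are equivalent.
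\begin{enumerate}[(i),nosep]
\item The group $\Ga$ is amenable.
\item The Borel chromatic numbers of the graphs in $\mathcal F$ are bounded.
\item Every graph in $\mathcal F$ with all degrees at least $3$ has a Borel sinkless orientation.
\end{enumerate}
If $\Ga$ is non-amenable, then for each $d\ge2$ some $d$-regular graph in $\mathcal F$ has Borel chromatic number $d+1$ and no Borel sinkless orientation.
\end{cory}

Let us describe the idea. Non-amenable groups carry invariant random forests of large degree, and it is tempting to play Marks's games on such a forest. This does not work. His argument relies on all vertices of the tree looking alike. A random forest is part of the point, so a Borel function can read it and consult a measurable solution, which exists by \cite{Be}.

We therefore start from a forest of much larger degree than needed, and let the players choose \emph{which subtree carries the constraints}. The winners of the games now vary from vertex to vertex. Determinacy shows that a Borel solution would allow each vertex to mark fewer than $d$ of its neighbours in such a way that each vertex receives at least $d$ marks. The invariant measure forbids this.

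\vspace{5pt}\textbf{Invariant rules.} The rules in Theorem~\ref{main} vary with the point. The motivating application in \cite{CGMPT}, to multicolored translates in $\R^n$, uses one fixed rule and an isometric action. In that setting non-amenability turns out to be no obstacle.

\begin{theorem}\label{isom}
Let $\Ga$ act on $\R^N$ by isometries, and let $X\subset\R^N$ be an invariant Borel set such that $\inf_{x\in X}|\ga x-x|>0$ for each $\ga\ne1$. Let $S\subset\Ga$ be finite and non-empty, and let $R\subset b^S$ be such that
$$
p:=1-\frac{|R|}{b^{|S|}}<\frac1{e\De},\qquad\text{where }\De=|S^{-1}S|.
$$
Then there is a Borel $f\colon X\to b$ with $(f(sx))_{s\in S}\in R$ for all $x\in X$.
\end{theorem}

\begin{cory}\label{compact}
The same conclusion holds when $X$ is a compact metrizable group and $S\subset X$ acts by left translations. In particular, if $b(1-\frac1b)^{|S|}<\frac1{e|S|^2}$, then $X$ has a Borel $b$-coloring in which every set $Sx$ contains all $b$ colors.
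\end{cory}

\vspace{5pt}\textbf{Previous results and open questions.} The theorem of \cite{CGMPT} was extended to limited exponential growth by Bernshteyn and Yu \cite{BY}. Under polynomial conditions, Bernshteyn and Weilacher \cite{BW} proved a Borel local lemma for finite asymptotic separation index, and Bernshteyn \cite{Be} proved measurable and Baire measurable versions without any geometric assumption. By the latter result, for large $k$ the failure in Theorem~\ref{main} is invisible to both measure and category.

The known counterexamples to the Borel local lemma come from the work of Marks \cite{Ma}; see also \cite{CJMST,Th}. They give its failure for groups with a non-abelian free subgroup. We know of no earlier counterexample for a group without one.

Several ideas in our proofs are borrowed. The games, and the way in which strategies are played against each other, are modelled on \cite{Ma}. Measurability of the set of won games was exploited by Brandt et al.\ \cite{Hom}. Letting an adversary choose a subgraph of a fixed and fully known graph, and finishing by a count of edges, is the scheme of the distributed lower bound for sinkless orientation in the supported LOCAL model \cite{SO}. The use of invariant forests in place of free subgroups goes back to Gaboriau and Lyons \cite{GL}, and our construction of the forests is a variant of the percolation arguments in \cite{BLS,PS}. The easy direction of Corollary~\ref{char} is a barycenter argument; compare \cite{NV}. Theorem~\ref{isom} builds on the Moser--Tardos algorithm \cite{MT} with shared random bits, as in \cite{CGMPT}, and on selecting the bits by a second local lemma, as in \cite{BY}. Here, however, the bits are shared by points which are close in $\R^N$.

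We do not treat the Borel local lemma for general amenable groups. We also leave two questions open. Does the Borel local lemma fail for some \emph{invariant} rule over every non-amenable group? And can the factor $\Om$ be dropped from Corollary~\ref{actions}? We do not know the answer to the second question even for a free group of rotations of the sphere.

\subsection{Basic notation and definitions}\mbox{}

For a free action we identify $b^{Sx}$ with $b^S$. A local rule is then a map from $X$ to a finite set, and it is \emph{Borel} if this map is Borel. We only need this case.

Let $\Ga$ act freely on $Y$. A \emph{measured subset} is a Borel set $W\subset Y$ with a Borel probability measure $\mu$ such that $\mu(\ga A)=\mu(A)$ whenever $A$ and $\ga A$ are Borel subsets of $W$. It obeys the \emph{mass transport principle}
\begin{equation}\label{mtp}
\int_W\sum_{z\in W\cap\Ga y}F(y,z)\,d\mu(y)=\int_W\sum_{z\in W\cap\Ga y}F(z,y)\,d\mu(y)
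\end{equation}
for every $F\ge0$ such that the maps $y\mapsto F(y,\ga y)$ are $\mu$-measurable.

Let $S\subset\Ga$ be finite and symmetric. A \emph{measured forest of range $S$} is an acyclic Borel graph on a measured subset, all of whose edges have the form $\{y,sy\}$ with $s\in S$.

For a standard Borel space $A$, freeness lets us view a point of $Y\times A^\Ga$ as a pair $(y,\lambda)$, where $\lambda\colon\Ga y\to A$ labels the orbit of $y$. In this notation the diagonal action is $\ga(y,\lambda)=(\ga y,\lambda)$.

\section{Games on a measured forest}\label{sec-games}

In this section we fix $d,k\ge2$, a free action on $Y$, and a measured forest $H$ of range $S_0$ on $(W,\mu)$ in which every degree is at least $dk$.

\subsection{Configurations}\mbox{}

A \emph{block} is a triple $\beta=(\ell,K,i)$, where $\ell\in W$, the set $K$ consists of $k$ neighbours of $\ell$ in $H$, and $i\in d$. We call $\ell$ the \emph{center}, the elements of $K$ the \emph{members}, and $i$ the \emph{color} of $\beta$. A \emph{configuration} is a non-empty set $\sigma$ of blocks such that
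\begin{enumerate}[(i),nosep]
\item different blocks of $\sigma$ have different centers;
\item every member of a block of $\sigma$ is a member of exactly one block of $\sigma$ of each color;
\item any two blocks of $\sigma$ are linked by a finite sequence of blocks of $\sigma$ in which consecutive blocks share a member.
\end{enumerate}
By (iii), a configuration lies in one tree of $H$, with its members and its centers on opposite sides of the bipartition of that tree. By (i), its incidence graph is therefore a subtree of $H$.

We encode $\sigma$ as a labelling of the orbit which contains it. The center of a block $(\ell,K,i)$ gets the label $(\{s\in S_0\colon s\ell\in K\},i)$, and all other points get a blank label. Let $A$ be the finite set of labels, let $X:=Y\times A^\Ga$, and let
$$
Z:=\{(v,\sigma)\colon \sigma\text{ is a configuration and $v$ is a member of a block of }\sigma\}\subset X.
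$$
This set is Borel, since its definition quantifies only over $\Ga$. Declare $(v,\sigma)$ and $(w,\sigma)$ to be $E_i$-equivalent if $v$ and $w$ are members of the same block of color $i$ in $\sigma$. Configurations exist, as we are about to see. Hence $(Z,E_0,\ldots,E_{d-1})$ is a $(d,k)$-system of range $S_0^2$ in the free action on $X$.

\subsection{The games}\mbox{}

Configurations can be grown from a single block. Suppose that finitely many blocks have been placed and that their incidence graph is a subtree of $H$. Call a member $w$ \emph{open} if it belongs to just one of these blocks, say with center $\ell$ and color $i$. To \emph{expand} $w$ means to add $d-1$ blocks which have $w$ as a member, one of each color other than $i$, with distinct centers different from $\ell$.

The degree assumption guarantees that this is possible. Since $w$ is a leaf of the current subtree, all the new vertices lie beyond $w$. So expansions of different open members do not interfere with each other, and the incidence graph remains a subtree.

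Fix a Borel function $f\colon Z\to d$. For a block $\beta=(\ell,K,i)$ and $v\in K$ we define a game $\mathcal G(v,\beta)$ between two players, Out and In. Removing the edge $\{v,\ell\}$ splits its tree into the side of $v$ and the side of $\ell$. At the start only $\beta$ has been placed. In each round $n=0,1,2,\ldots$
\begin{enumerate}[(1),nosep]
\item Out expands all the currently open members on the side of $v$, and then
\item In expands all the currently open members on the side of $\ell$.
\end{enumerate}
Thus in round $0$ Out expands $v$, and In expands the points of $K\setminus\{v\}$. The blocks placed during a play form a configuration $\sigma$. Out wins if $f(v,\sigma)=i$, and In wins otherwise.

Each player has finitely many options at each move, and the payoff set is Borel. By Martin's theorem \cite{Mar}, one of the players has a winning strategy. We say that $\beta$ is \emph{safe at $v$} if this player is In. The next two lemmas combine the strategies of In and of Out, respectively.

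\begin{lemma}\label{point}
There are no $v\in W$ and blocks $\beta_0,\ldots,\beta_{d-1}$ with distinct centers such that each $\beta_i$ has color $i$ and is safe at $v$.
\end{lemma}

\begin{proof}
Suppose that they exist. We play the games $\mathcal G(v,\beta_i)$, $i\in d$, side by side, with In following a winning strategy in each. In round $0$ of the $i$-th game, Out places the blocks $\beta_j$ with $j\ne i$. In round $n+1$ of the $i$-th game, Out places all the blocks which In placed in round $n$ of the other $d-1$ games.

By induction, the members which Out has to expand in round $n+1$ are exactly those which In expanded in round $n$ of the other games. So these moves are legal. All $d$ plays produce the same configuration $\sigma$. Since In wins each of them, $f(v,\sigma)\ne i$ for every $i\in d$, which is absurd.
\end{proof}

\begin{lemma}\label{block}
If a block $\beta=(\ell,K,i)$ is safe at none of its members, then $f$ is identically equal to $i$ on some $E_i$-class.
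\end{lemma}

\begin{proof}
By determinacy, Out has a winning strategy in $\mathcal G(v,\beta)$ for each $v\in K$. We play these $k$ games side by side, with Out following these strategies. In round $n$, Out first moves in all the games. Then in $\mathcal G(v,\beta)$ the player In places all the blocks which Out has just placed in the games $\mathcal G(w,\beta)$, $w\in K\setminus\{v\}$.

This is legal, because the open members on the side of $\ell$ in $\mathcal G(v,\beta)$ are exactly those which Out has just expanded in the other games. All the plays produce the same configuration $\sigma$, and $f(v,\sigma)=i$ for all $v\in K$. The set $K\times\{\sigma\}$ is the required class.
\end{proof}

\section{Preliminaries on invariant forests}

\subsection{Kernels with exponential decay}\mbox{}

A \emph{decaying kernel} in a free action consists of a measured subset $(W,\mu)$ and a Borel function $P\colon W\times W\to[0,1]$ such that, for some finite symmetric set $S_1\ni1$ and some $\rho\in(0,1)$,
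\begin{enumerate}[(i),nosep]
\item $P(y,z)=P(z,y)$, and $P(y,z)=0$ unless $z\in S_1y$;
\item $\sum_zP(y,z)=1$ for all $y\in W$;
\item the matrix powers of $P$ satisfy $P^n(y,z)\le\rho^n$ for all $y,z$ and $n$.
\end{enumerate}

\begin{lemma}\label{kernel}
Under either assumption of Theorem~\ref{systems}, there is a free action which has an equivariant Borel map to $Y$ and contains a decaying kernel.
\end{lemma}

\begin{proof}
(a) By Kesten's theorem \cite{Ke}, there is a finite symmetric $S_1\ni1$ such that averaging over $S_1$ has norm $\rho<1$ on $\ell^2(\Ga)$. Take $W=\Om$ with the product measure, and put $P(y,sy):=1/|S_1|$ for $s\in S_1$.

(b) The action on $Y\times\Om$ is free. By Lemmas~\ref{maharam} and~\ref{peel} in the appendix, some free action with an equivariant Borel map to $Y\times\Om$ contains the following: a measured subset $W$ on which a Schreier graph induces a graph such that, for some $\eps>0$, at least $\eps|F|$ edges leave each finite set $F$.

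Let $D$ bound the degrees of this graph, and let $L$ be its Laplacian. On the $\ell^2$-space of each component we have $\eps^2/(2D)\le L\le2D$, by the discrete Cheeger inequality \cite{Mo}. Thus $P:=I-L/(2D)$ is symmetric and stochastic, and its norm is at most $1-\eps^2/(4D^2)$.
\end{proof}

\subsection{Forests of large degree}\mbox{}

\begin{lemma}\label{forest}
Suppose that a free action on $Y_1$ contains a decaying kernel. There is a constant $C_1$ with the following property. For every $m\ge2$, some free action with an equivariant Borel map to $Y_1$ contains a measured forest with all degrees at least $m$, whose range has at most $m^{C_1}$ elements.
\end{lemma}

\begin{proof}
Let $W,\mu,P,S_1,\rho$ be as above. Let $t$ be the least integer with $2m\rho^t\le\frac12$, and put $Q:=P^t$ and $S_0:=S_1^t$. As $t=O(\log m)$, we have $|S_0|\le m^{C_1}$ for a suitable $C_1$.

Join each pair of distinct points $y,z\in W$ independently with probability $2mQ(y,z)\le\frac12$. Formally, we pass to the action on $Y_1\times([0,1]^{S_0})^\Ga$, and to the preimage of $W$ with the product measure. We fix a Borel linear order on $Y_1$. For $y<sy$ in $W$ with $s\in S_0$, we join $(y,\lambda)$ to $(sy,\lambda)$ if $\lambda(y)(s)<2mQ(y,sy)$. This defines a Borel graph on a measured subset.

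The expected degree of $y$ is $2m(1-Q(y,y))\ge2m-\frac12$. An edge at $y$ which lies on a cycle is the first edge of an oriented cycle starting at $y$. The expected number of such oriented cycles is at most
$$
\sum_{n\ge3}(2m)^nQ^n(y,y)\le\sum_{n\ge3}(2m\rho^t)^n\le\frac14 .
$$
So deleting all the edges which lie on cycles leaves a Borel forest of average degree at least $2m-\frac34$.

Now delete all the vertices of degree less than $m$, and repeat this step countably many times. The forest is locally finite, so each surviving vertex has at least $m$ surviving neighbours. Charge to each deleted vertex the at most $m-1$ edges which it had when it was deleted. If almost every vertex were deleted, then by \eqref{mtp} the average degree would have been at most $2(m-1)$. Hence the survivors form a Borel set of positive measure. We restrict the forest to this set and normalize the measure.
\end{proof}

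\section{Local Lemma for actions of non-amenable groups}

\subsection{Analysis of the games}\mbox{}

\begin{theorem}\label{analysis}
The $(d,k)$-system constructed in Section~\ref{sec-games} is a Marks system.
\end{theorem}

\begin{proof}
Let $f\colon Z\to d$ be Borel. For $v\in W$ and $i\in d$, let $M_i(v)$ be the set of centers of those blocks of color $i$ which are safe at $v$. If all the sets $M_0(v),\ldots,M_{d-1}(v)$ had at least $d$ elements, we could greedily choose distinct representatives, contrary to Lemma~\ref{point}. So we may let $i(v)$ be the least color with $|M_{i(v)}(v)|\le d-1$. We say that $v$ \emph{marks} the elements of $M_{i(v)}(v)$, all of which are neighbours of $v$.

Describe the blocks in the orbit of $v$ by the group elements which carry $v$ to their centers and members. Moves can then be coded by natural numbers, with the first player to move illegally losing. For each of the finitely many descriptions of a block $\beta$ with member $v$, the payoff of $\mathcal G(v,\beta)$ is Borel jointly in $v$ and in the sequence of moves. By Lemma~\ref{measurable}, the set $\{v\colon v\text{ marks }sv\}$ is therefore $\mu$-measurable for each $s\in S_0$.

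Each vertex marks at most $d-1$ vertices. By \eqref{mtp}, some $\ell\in W$ is marked by at most $d-1$ vertices. At least
$$
dk-(d-1)=d(k-1)+1
$$
neighbours of $\ell$ do not mark it. Among them there is a set $K$ of $k$ vertices $v$ with a common value $i(v)=i$. We have $\ell\notin M_i(v)$ for all $v\in K$, so the block $(\ell,K,i)$ is safe at none of its members. Lemma~\ref{block} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{systems}]
Apply Lemma~\ref{kernel}, then Lemma~\ref{forest} with $m=dk$, and then Theorem~\ref{analysis}. We obtain a free action on a space $X$, an equivariant Borel map $\pi\colon X\to Y$, and a Marks $(d,k)$-system in $X$ whose range has at most $(dk)^{2C_1}$ elements.

Choose a Borel injection $\iota\colon X\to[0,1]$. Since the action on $X$ is free, the map
$$
x\mapsto\bigl(\pi(x),(\iota(\ga^{-1}x))_{\ga\in\Ga}\bigr)
$$
takes values in $Y\times\Om$. It is an equivariant Borel injection, so it carries our system to a Marks system of the same range.
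\end{proof}

\subsection{Failure of the Borel Local Lemma}\mbox{}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{actions}]
Under either assumption of Theorem~\ref{systems}, take a Marks $(b,k)$-system $(Z,E_0,\ldots,E_{b-1})$ of range $S$, where $|S|\le(bk)^C$. For $x\notin Z$ let $\mathbf R(x):=b^{Sx}$. For $x\in Z$ let $\mathbf R(x)$ consist of those functions on $Sx$ which, for each $i\in b$, are not identically $i$ on the $E_i$-class of $x$.

This rule is Borel and has $p(x)\le b\cdot b^{-k}$. By the definition of a Marks system, no Borel function satisfies it. Finally, $\De\le(bk)^{2C}$, so \eqref{lll} holds when $k$ is large.
\end{proof}

\begin{remarks}
(i) One can also count only the dependencies which really occur. In a Marks $(2,k)$-system, regard each $E_i$-class as one constraint, which forbids the constant value $i$. Each constraint then fails with probability $2^{-k}$ and shares variables with exactly $k$ others. For constraints of bounded size with at most $k$ neighbours each, any smaller bound on the probability guarantees a Borel solution \cite{BGR,Be}. Thus over every non-amenable group the threshold is exactly the same as for arbitrary Borel graphs \cite{Th}.

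(ii) The proof of Theorem~\ref{main} uses only case (a) of Lemma~\ref{kernel}, and so it does not need Lemmas~\ref{maharam} and~\ref{peel}.
\end{remarks}

\begin{proof}[Proof of Corollary~\ref{char}]
Let $\Ga$ be non-amenable. The classes of a Marks $(d,2)$-system are the edges of a $d$-regular graph in $\mathcal F$; we give the $E_i$-classes color $i$. This graph has no proper Borel coloring of its vertices with $d$ colors, and it has one with $d+1$ colors by \cite{KST}. Given a Borel sinkless orientation, let $f(x)$ be the least color of an edge leaving $x$. Then no edge of color $i$ has $f=i$ at both ends, which is a contradiction. This proves the last assertion, and shows that (ii) and (iii) each imply (i).

Now let $\Ga$ be amenable, and let $F\in\mathcal F$ be a subgraph of $G(S)$, with $S$ symmetric. Choose a finite non-empty $\Phi\subset\Ga$ with $|\Phi s\setminus\Phi|\le|\Phi|/10$ for all $s\in S$, and fix a Borel linear order on $\Om$. For a vertex $x$ and $z\in\Phi x$, let $c(x,z)$ be the least vertex in the component of $x$ in the graph which $F$ induces on $\Phi^{-1}z$. Let $m_x$ be the distribution of $c(x,z)$ when $z$ is uniform in $\Phi x$.

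If $x$ and $y$ are adjacent, then $c(x,z)=c(y,z)$ for all $z\in\Phi x\cap\Phi y$. So $m_x$ and $m_y$ differ by at most $\frac1{10}$ on any set. Let $T_{xy}$ be the side of the edge $\{x,y\}$ which contains $y$. Then $m_x(T_{xy})+m_y(T_{yx})\ge\frac9{10}$. Say that $x$ \emph{claims} this edge if $m_x(T_{xy})>\frac13$. Every edge is claimed, and every vertex claims at most two edges.

Orient each edge towards its least claimant. All in-degrees are then at most $2$, which gives (iii). It also follows that $F$ is the union of two graphs of bounded degree, each generated by one Borel function. Each of these has Borel chromatic number at most $3$ by \cite{KST}, so that of $F$ is at most $9$. This gives (ii).
\end{proof}

\subsection{Invariant rules and isometric actions}\mbox{}

\begin{proof}[Proof of Theorem~\ref{isom}]
Call two points $x,y$ \emph{dependent} if $Sx\cap Sy\ne\emptyset$, and likewise for two elements of $\Ga$. We will choose a large integer $u$, and then a small $\delta>0$. Partition $\R^N$ into half-open grid cubes of side $\delta$, and let $Q(v)$ be the cube containing $v$. A \emph{table} assigns a value $\rnd(Q,j)\in b$ to each cube $Q$ and each $j\in\N$.

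Given a table, we run the Moser--Tardos algorithm. The current value of $v\in X$ is $\rnd(Q(v),j)$, where the counter $j$ of $v$ starts at $0$. In round $n$ we take a Borel maximal set of pairwise independent points among those at which the rule is violated; such a set exists by \cite{KST}. For each $x$ in this set we increase the counters of all the points of $Sx$ by one, and we call $(x,n)$ a \emph{resampling}.

The \emph{history} of a resampling is the smallest set which contains it, and which together with any $(y,n)$ contains all resamplings $(y',n')$ with $n'<n$ and $y'$ dependent on $y$. Histories are finite. By maximality, each resampling in round $n>0$ depends on one in round $n-1$. So if all histories have fewer than $u$ elements, then the values after $u$ rounds form a Borel solution.

Otherwise, consider a history with at least $u$ elements which ends in the earliest possible round. It consists of its last resampling and of at most $\De$ earlier histories. Hence it has at most $\De u$ elements. It thus suffices to find a table for which no history has between $u$ and $\De u$ elements.

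A \emph{shape} is a finite set $\theta\subset\Ga\times\N$, in which the second coordinate is called the depth, such that
\begin{enumerate}[(i),nosep]
\item $(1,0)$ is the unique element of depth $0$;
\item different elements of the same depth are independent;
\item each element of depth $j>0$ depends on an element of depth $j-1$.
\end{enumerate}
Choose a parent for each element as in (iii), and label the edge from a parent $\ga$ to its child $\ga'$ by $\ga'\ga^{-1}\in S^{-1}S$. This encodes $\theta$ by a rooted subtree of the $\De$-ary tree. So there are at most $(e\De)^m$ shapes with $m$ elements.

For a shape $\theta$ and $x\in X$, let $B(\theta,x)$ be the set of tables such that for every $(\ga,j)\in\theta$ we have
$$
\bigl(\rnd(Q(s\ga x),h(s\ga,j))\bigr)_{s\in S}\notin R,
$$
where $h(g,j)$ is the number of $(\ga',j')\in\theta$ with $j'>j$ and $g\in S\ga'$.

\begin{claim}
If a resampling $(x,n)$ has a history with $m$ elements, then the table lies in $B(\theta,x)$ for a shape $\theta$ with $m$ elements.
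\end{claim}

\begin{proof}[Proof of Claim]
Replace each $(\ga x,n')$ in the history by $(\ga,j)$. Here $j$ is the greatest length of a chain of resamplings from $(\ga x,n')$ to $(x,n)$ in which the rounds increase and consecutive terms are dependent. Of two dependent resamplings, the earlier one gets the greater depth. So we obtain a shape with $m$ elements, and $h(s\ga,j)$ is the counter of $s\ga x$ just before the resampling in question. At that moment the rule was violated at $\ga x$.
\end{proof}

From now on we consider only the finitely many shapes with $u\le|\theta|\le\De u$. Each involves at most $L:=|S|\De u$ group elements $s\ga$. By the assumption on $X$, we can take $\delta$ so small that different elements among these send every $x\in X$ to different cubes. For a uniformly random table, the entries which appear in the definition of $B(\theta,x)$ are then distinct. So this event has probability $p^{|\theta|}$.

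\begin{claim}
For each shape $\theta$ and each cube $Q$, at most $C_NL^{N+1}$ different events $B(\theta,x)$ involve $Q$. The constant $C_N$ depends only on $N$.
\end{claim}

\begin{proof}[Proof of Claim]
There are at most $L$ choices of the element $g=s\ga$ with $gx\in Q$. Fix one. For each element $g'=s'\ga'$, the set $g'g^{-1}Q$ has diameter $\delta\sqrt N$, so it meets at most $N(\sqrt N+1)$ grid hyperplanes. Hence, for $x\in g^{-1}Q$, all the cubes $Q(g'x)$ are determined by the position of $x$ relative to at most $LN(\sqrt N+1)$ hyperplanes. An arrangement of $r\ge1$ hyperplanes in $\R^N$ has $O_N(r^N)$ faces, and the claim follows.
\end{proof}

Each event involves at most $L$ cubes. Therefore the probabilities of the distinct events which share a table entry with a given one, including that event itself, add up to at most
$$
C_NL^{N+2}\sum_{m\ge u}(e\De p)^m .
$$
This bound does not depend on $\delta$. Since $e\De p<1$, we can choose $u$ so that it is at most $\frac14$. The general local lemma \cite[Lemma~5.1.1]{AS} now applies, with the weight of each event equal to twice its probability. So any finitely many of the events can be avoided. They are clopen subsets of the compact space of tables, and hence some table avoids all of them.
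\end{proof}

\begin{proof}[Proof of Corollary~\ref{compact}]
By the Peter--Weyl theorem, there is a continuous homomorphism $\phi\colon X\to U(n)$ which is injective on $S$. The group generated by $\phi(S)$ acts by left multiplication on the space of $n\times n$ matrices. This action is isometric for the Hilbert--Schmidt norm, and $|\ga x-x|=|\ga-1|$ for $x\in U(n)$. Also $|\phi(S)^{-1}\phi(S)|\le|S^{-1}S|$. Apply Theorem~\ref{isom} to $U(n)$ and compose the solution with $\phi$. For the last assertion, let $R$ be the set of surjections $S\to b$.
\end{proof}

\appendix
\section{Some standard lemmas}

The three facts below are known. We state them in the form in which they were used.

\begin{lemma}\label{measurable}
Let $W$ be a standard Borel space and let $B\subset W\times\N^\N$ be Borel. The set of those $v\in W$ for which a given player has a winning strategy in the game with payoff set $B_v$ is measurable with respect to every Borel probability measure.
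\end{lemma}

\begin{proof}
For each player, having a winning strategy is a $\Sigma^1_2$ statement about $v$ and a Borel code for $B$. By Borel determinacy, ZFC proves that exactly one of the two statements holds. So our set is provably $\Delta^1_2$ in a real parameter. Such sets are universally measurable, by a theorem of Solovay and of Fenstad and Normann \cite{FN}.
\end{proof}

\begin{lemma}\label{maharam}
Suppose that a free action on $Y$ is not measure-hyperfinite. Then some free action with an equivariant Borel map to $Y$ has a measured subset $(W,\mu)$ on which a Schreier graph induces a graph that is not hyperfinite on any $\mu$-conull set.
\end{lemma}

\begin{proof}
Let $\nu$ be a measure which witnesses the assumption. After averaging its translates, we may assume that it is quasi-invariant. Discard an invariant null set and form the Maharam extension. This is a free action on $Y\times\R$ which preserves a $\sigma$-finite measure and commutes with the translations of $\R$.

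A free non-singular action on $Y$ is hyperfinite almost everywhere if and only if there is an equivariant conditional expectation $L^\infty(\Ga\times Y)\to L^\infty(Y)$ \cite{CFW,AEG}. A weak$^*$ limit point of the averages over translations by $[-n,n]$ is an equivariant conditional expectation $L^\infty(Y\times\R)\to L^\infty(Y)$. So an expectation for $Y\times\R$ would give one for $Y$ by composition. Hence the Maharam extension is not hyperfinite almost everywhere.

Exhaust $Y\times\R$ by increasing sets $W_n$ of finite measure, and $\Ga$ by increasing finite symmetric sets $S_n$. Hyperfiniteness almost everywhere passes to increasing unions, by the Dye--Krieger theorem \cite{KM}. So for some $n$ the graph induced by $G(S_n)$ on $W_n$ is as required.
\end{proof}

\begin{lemma}[cf.\ \cite{BLS}]\label{peel}
Let $G$ be the graph on $(W,\mu)$ given by Lemma~\ref{maharam}. There are $\eps>0$ and a Borel set $W'\subset W$ of positive measure such that each finite $F\subset W'$ sends at least $\eps|F|$ edges to $W'\setminus F$.
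\end{lemma}

\begin{proof}
The finite connected sets have a Borel coloring by countably many colors in which different sets of the same color are disjoint \cite{KM}. Fix $\eps>0$ and go through the colors, visiting each one infinitely often. At each step, remove every set $F$ of the current color which is contained in the remaining set and sends fewer than $\eps|F|$ edges to the rest of it. By local finiteness, the set $W'$ of vertices which are never removed has the required property for connected $F$, and hence for all finite $F$.

If $W'$ is null, then the removed sets partition almost all of $W$ into finite pieces. By \eqref{mtp}, the vertices with a neighbour in another piece have measure at most $2\eps$. Suppose that this happens for each $\eps=2^{-j}$. By the Borel--Cantelli lemma, almost every edge is then cut by only finitely many of these partitions. Taking for each $n$ the common refinement of the partitions with $j\ge n$ shows that $G$ is hyperfinite on a conull set, which is a contradiction.
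\end{proof}

\end{document}
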